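\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\dvb}{\dv_{\bar g}}
\newcommand{\ef}{\mathfrak{e}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\gb}{{\bar g}}
\newcommand{\Eb}{\bar E}
\newcommand{\nb}{{\bar\nu}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\src}{\mathsf{s}}
\newcommand{\Om}{\Omega}
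\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks
\title{A sharp third law for the Einstein--Maxwell--Klein--Gordon system without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Hod--Piran conjecture: a scalar field of charge $\ef$ and mass $\mf$ cannot produce an extremal Reissner--Nordstr\"om black hole of mass $M$ in finite time if $(\ef^2-\mf^2)M^2\leq\frac14$. More precisely, in this range a round section of the extremal horizon neither has a compact interior nor encloses a trapped surface. We assume no symmetry, no maximal slicing, and nothing about the topology of the interior or the earlier history of the horizon. The statement was known for $\mf\geq|\ef|$, and for spherically symmetric characteristic gluing, where the constant $\frac14$ is known to be optimal. We deduce it from a quasi-local mass--charge inequality for small spheres, which holds although the matter violates the local mass--charge inequality.

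\medskip
\noindent\textbf{Keywords.} third law of black hole mechanics, charged scalar field, Breitenlohner--Freedman bound, warped Jang equation, $\mu$--bubble, Dirac operator.
\end{abstract}

\tableofcontents

\section{Introduction}
The third law of black hole mechanics, proposed by Bardeen--Carter--Hawking \cite{BCH} and formulated precisely by Israel \cite{Israel}, says that a black hole cannot become extremal in finite advanced time. Kehle--Unger \cite{KU} showed that a charged scalar field can violate it. Here we determine, outside of any symmetry class, the range of parameters in which such a field cannot create an extremal Reissner--Nordstr\"om black hole.

\subsection{Einstein--Maxwell--Klein--Gordon system}
Fix $\ef\in\mathbb{R}$ and $\mf\geq0$. The unknowns are a $1+3$--dimensional spacetime $(\mathcal{M},\mathbf{g})$, a Maxwell field $\mathbf{F}$, and a complex scalar field $\phi$. Locally $\mathbf{F}=d\mathbf{A}$ and $D=\boldsymbol{\nabla}+i\ef\mathbf{A}$. With $\dag$ denoting complex conjugation, the Einstein--Maxwell--Klein--Gordon (EMKG) system reads
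\begin{align}
\begin{split}\label{EMKG}
\mathbf{Ric}_{\mu\nu}&=2\mathbf{F}_{\mu\alpha}\mathbf{F}_\nu{}^{\alpha}-\tfrac12\mathbf{g}_{\mu\nu}\mathbf{F}_{\alpha\beta}\mathbf{F}^{\alpha\beta}+2\Re\big(D_\mu\phi\,(D_\nu\phi)^\dag\big)+\mf^2|\phi|^2\mathbf{g}_{\mu\nu},\\
\boldsymbol{\nabla}^\mu\mathbf{F}_{\mu\nu}&=\ef\,\Im(\phi^\dag D_\nu\phi),\\
D^\mu D_\mu\phi&=\mf^2\phi.
\end{split}
\end{align}
This is the normalization of \cite{Lee}. The Reissner--Nordstr\"om solution of mass $M$ and charge $Q$ has $\phi=0$, radial electric field $Q/r^2$, and metric
\begin{equation*}
-\Big(1-\frac{2M}{r}+\frac{Q^2}{r^2}\Big)d\mathrm{v}^2+2\,d\mathrm{v}\,dr+r^2g_{\mathbb{S}^2}.
\end{equation*}
It is \emph{extremal} if $|Q|=M$, in which case the event horizon is $\{r=M\}$.

\subsection{Violations of the third law}
In \cite{KU}, Kehle--Unger used spherically symmetric characteristic gluing to construct solutions of \eqref{EMKG} which arise from regular data and are exactly extremal Reissner--Nordstr\"om at late advanced times. Their construction needs $|\ef|M$ large and $\mf/|\ef|$ small. Gadioux--Reall--Santos \cite{GRS} and Lee \cite{LeeNum} explored the admissible parameters numerically. For the vacuum equations, we refer to Crump--Gadioux--Reall--Santos \cite{CGRS} in five dimensions and to Czimek \cite{Czimek} for gluing to extremal Kerr horizons.

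\subsection{Obstructions to extremality}
\subsubsection{Matter obeying the local mass--charge inequality}
Reall \cite{Reall} proved that a section of an extremal Reissner--Nordstr\"om horizon has no compact interior if the matter satisfies the local mass--charge inequality of Gibbons--Hull \cite{GH}. Such a black hole therefore cannot form in collapse. McSharry--Reall \cite{MR} extended this to black holes which did not form in collapse, and to a negative cosmological constant. These results need no symmetry, but they apply to \eqref{EMKG} only when $\mf\geq|\ef|$. In particular, they do not cover any massless charged field.

\subsubsection{Light scalar fields}
For $\mf=0$, Schneider \cite{Schneider} showed that spherically symmetric gluing to an extremal horizon requires $|\ef|M>\frac13$. Guided by the threshold for Schwinger pair production, Hod and Piran then made the following conjecture.
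\begin{conj}[Hod--Piran \cite{HP1,HP2}]\label{HP}
An extremal Reissner--Nordstr\"om black hole of mass $M$ cannot form dynamically, in finite time, in a solution of \eqref{EMKG} if
\begin{equation}\label{BF}
(\ef^2-\mf^2)M^2\leq\frac14.
\end{equation}
\end{conj}
Condition \eqref{BF} is the Breitenlohner--Freedman bound \cite{BF} for $\phi$ in the near-horizon geometry $AdS_2\times\mathbb{S}^2$. Very recently, Lee settled the corresponding gluing problem in spherical symmetry.
\begin{thm}[Lee \cite{Lee}]\label{Leethm}
Let $n\geq0$, and fix a symmetry sphere of radius less than $M$ in Minkowski space or in a Schwarzschild exterior. A spherically symmetric $C^n$ characteristic gluing of this sphere to the extremal Reissner--Nordstr\"om horizon of mass $M$ exists if and only if $(\ef^2-\mf^2)M^2>\frac14$.
\end{thm}
The obstruction in Theorem \ref{Leethm} is a monotonicity formula for ordinary differential equations along one smooth symmetric cone. It leaves open whether extremality can be reached with the help of gravitational or electromagnetic radiation, or by merging several black holes. We know of no earlier result which excludes this for any $\mf<|\ef|$.

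\subsection{Rough versions of the main theorems}
We formulate the impossibility of formation in the manner of \cite{Reall,MR}.
\begin{thm}[Third law (first version)]\label{thirdintro}
Consider a smooth solution of \eqref{EMKG} containing a region which coincides with the part $\{r\geq M,\ \mathrm{v}\geq \mathrm{v}_0\}$ of an extremal Reissner--Nordstr\"om solution. Let $S$ be a symmetry sphere on its horizon. If \eqref{BF} holds, then there is no compact, connected, oriented spacelike hypersurface $\Om$, issuing from $S$ into the black hole, such that
\begin{itemize}
\item $\partial\Om=S$, or
\item $\partial\Om=S\sqcup T$, where $T$ is a finite union of weakly trapped surfaces.
\end{itemize}
\end{thm}
The first case excludes formation in gravitational collapse. The second excludes formation from any number of pre-existing black holes containing trapped surfaces. Thus Conjecture \ref{HP} is true, and by Theorem \ref{Leethm} the constant $\frac14$ cannot be increased. Theorem \ref{thirdintro} is a special case of Theorem \ref{thirdlaw}, which makes no assumption on the exterior of $S$ and allows additional matter.

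The same method bounds the size of an overcharged body from below.
\begin{thm}[Size of overcharged bodies]\label{sizeintro}
Let $S$ be a symmetry sphere of radius $r$ in a region where a smooth solution of \eqref{EMKG} is Reissner--Nordstr\"om with $|Q|>M$. Suppose that a hypersurface $\Om$ of one of the two types above issues from $S$ towards smaller $r$. Then $(\ef^2-\mf^2)r^2>\frac14$.
\end{thm}
Both results follow from Theorem \ref{main}, a lower bound for a Dirac eigenvalue of $S$ which plays the role of a quasi-local inequality $M\geq|Q|$.

\subsection{Main difficulty and new ingredients}
\subsubsection{A Hardy inequality from the boundary}
For a scalar field, the local mass--charge inequality holds up to the term
\begin{equation}\label{defect}
\big|\nabla|\phi|\big|^2-(\ef^2-\mf^2)|\phi|^2.
\end{equation}
In an exact extremal throat, and under \eqref{BF}, Hardy's inequality shows that \eqref{defect} has nonnegative integral against the static lapse. A general interior may contain large regions in which no such inequality holds. We remove them by minimizing a weighted $\mu$--bubble functional, in the sense of Gromov \cite{Gromov}. The minimizer is used twice. Its minimality and the coarea formula give the Hardy inequality outside the bubble, with the sharp constant. Its stability shows that the bubble is an admissible inner boundary for a spinor argument of the type introduced by Herzlich \cite{Herzlich}. The conclusion is a conformal eigenvalue bound, as in Hijazi--Montiel \cite{HM}. See Raulot \cite{Raulot1,Raulot2} for related charged and spacetime estimates.

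\subsubsection{A coupled Jang system}
The preceding argument is Riemannian. The Jang equation of Schoen--Yau \cite{SY} does not reduce our problem to it, because its divergence term produces an uncontrolled cross term with the electric field $E$. For the warped Jang metrics $g+e^{2\psi}df^2$ of Bray--Khuri \cite{BK}, used with charge by Disconzi--Khuri \cite{DK}, this term can be absorbed if $\psi$ solves a second equation, coupled to the first.

Coupled systems for a graph and a conformal factor were recently treated in OpenAI's preprints on the spacetime Penrose inequality \cite{OAI1,OAI2}. Three devices which we use appear there: an artificial filling, a floor for the second unknown, and the use of the graph height to separate off a bad region. We do not use any result of those papers, which concern neutral data or source-free Maxwell fields. Our system consists of two equations in divergence form, and we solve it by the maximum principle and Moser iteration.

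\subsubsection{Shielding}
To bound $\psi$ from above, we add to its equation a term with an unfavorable sign. The scalar field enters our energy condition through a function $\eta$, in the combination $|d\eta|-c\eta-\eta^2$. The same kind of expression governs the shielding theorem of Lesourd--Unger--Yau \cite{LUY}. We can therefore absorb the errors by increasing $\eta$ wherever the graph is high or steep. What remains is supported on a set of small volume and is controlled by the Sobolev inequality.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{secsetup} fixes the notation and derives the energy condition.
\item Section \ref{secmain} states the main theorem and deduces it from three intermediate results.
\item Section \ref{secstrict} makes the energy condition strict and fills in the trapped surfaces.
\item Sections \ref{secsystem} and \ref{secreduction} solve the coupled system and carry out the reduction to Riemannian data.
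\item Section \ref{secriem} proves the Riemannian eigenvalue estimate.
\item Section \ref{secconclusion} derives the third law.
\item Appendix \ref{app} contains the curvature computation for warped Jang graphs.
\end{itemize}

\section{Geometric setup}\label{secsetup}
Throughout, $\Om$ is a compact, connected, oriented $3$--manifold with nonempty boundary, and all data are smooth. Norms, operators and integrals refer to the metric $g$ unless indicated otherwise.

\subsection{Initial data sets}
For a Riemannian metric $g$ of scalar curvature $R$ and a symmetric $2$--tensor $k$, set
\begin{equation*}
\mu:=\tfrac12\big(R+(\tr k)^2-|k|^2\big),\qquad J:=\dv\big(k-(\tr k)g\big).
\end{equation*}
\begin{df}\label{dfdata}
An \emph{EMKG data set} consists of $(\Om,g,k)$, two vector fields $E,B$, and two sections $\phi,\Pi$ of a Hermitian line bundle with unitary connection $D$, such that the quantities
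\begin{align*}
\mu'&:=\mu-|E|^2-|B|^2-|\Pi|^2-|D\phi|^2-\mf^2|\phi|^2,\\
J'&:=J+2(E\times B)^\flat-2\Re(\Pi^\dag D\phi),\\
\rho'&:=\dv E-\ef\,\Im(\phi^\dag\Pi)
\end{align*}
satisfy
\begin{equation}\label{extra}
\mu'\geq\sqrt{|J'|^2+4\rho'^2}.
\end{equation}
\end{df}
A spacelike hypersurface with future unit normal $n$ in a solution of \eqref{EMKG} carries such data, with $k=\boldsymbol{\nabla}n$, $E=\mathbf{F}(\cdot,n)$, $\Pi=D_n\phi$, and $\mu'=0$, $J'=0$, $\rho'=0$. Condition \eqref{extra} permits further matter obeying the local mass--charge inequality.

\subsection{Surfaces}
Let $S$ be a closed connected surface with unit normal $\nu$, induced metric $\ga$ and Gauss curvature $K$. On $\partial\Om$ we take $\nu$ to point outward. We write $X_\nu:=\ip{X}{\nu}$ and
\begin{equation*}
H:=\dv_S\nu,\qquad P:=\tr_Sk,\qquad\theta_\pm:=P\pm H,\qquad Q(S):=\frac1{4\pi}\int_SE_\nu.
\end{equation*}
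We call $S$ \emph{untrapped} if $H>|P|$, and then set $\HH:=\sqrt{H^2-P^2}$. We call $S$ \emph{weakly trapped} if $P\leq-|H|$ everywhere or $P\geq|H|$ everywhere.

Let $\chi_+$ be the restriction of $\nabla\nu+k$ to $TS$, and let $\zeta$ be the tangential part of $k(\nu,\cdot)$. The variation of $\theta_+$ with normal speed $\vp$ is linear in $\vp$, and for $\vp>0$ it is given by (see \cite{AMS,Galloway})
\begin{align}
\begin{split}\label{variation}
\vp^{-1}\delta_\vp\theta_+={}&\dv_S(\zeta-d\log\vp)-|\zeta-d\log\vp|^2+K-\mu-J(\nu)\\
&-\tfrac12|\chi_+|^2+\theta_+\big(\tr k-\tfrac12\theta_+\big).
\end{split}
\end{align}
A surface with $\theta_+=0$ is \emph{stable} if $\delta_\vp\theta_+\geq0$ for some $\vp>0$.

\subsection{Dirac operators}
For a metric $\ga$ on the $2$--sphere, let $\lambda_1(\ga)$ be the least nonnegative eigenvalue of the Dirac operator. The spectrum is symmetric about $0$, and $\lambda_1=1/r$ for a round sphere of radius $r$. B\"ar's inequality \cite{Bar} states that
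\begin{equation}\label{Bar}
\lambda_1(\ga)^2\,\mathrm{Area}(\ga)\geq4\pi.
\end{equation}
\begin{lem}\label{BG}
If $\ga_t$ is a smooth family of metrics and $\ga_0$ is round of radius $1$, then $\lambda_1(\ga_t)^2\,\mathrm{Area}(\ga_t)=4\pi+o(t)$.
\end{lem}
\begin{proof}
By Bourguignon--Gauduchon \cite{BG}, the derivative of the Dirac operator is $-\frac12\sum\dot\ga_{ij}\,e_i\cdot\nabla_j$ plus Clifford multiplication by a real $1$--form. The eigenspace of $\ga_0$ for the eigenvalue $1$ consists of the Killing spinors, which satisfy $\nabla_j\epsilon=-\frac12e_j\cdot\epsilon$ and have constant length. On this space, the quadratic form of the derivative is therefore the scalar $-\frac1{16\pi}\int\tr\dot\ga$. This equals $-\frac12\frac{d}{dt}\log\mathrm{Area}(\ga_t)$ at $t=0$, and first order perturbation theory gives the claim.
\end{proof}
Let $\DD$ be the Dirac operator of a compact oriented $3$--manifold whose boundary is a union of spheres. The restricted spinor bundle can be identified with that of the boundary in such a way that the intrinsic Dirac operator $\DD_\partial$ satisfies (see \cite{HMZ})
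\begin{equation}\label{Reilly}
\int\Big(|\nabla\epsilon|^2-|\DD\epsilon|^2+\frac R4|\epsilon|^2\Big)=\int_\partial\Big(\Re\ip{\DD_\partial\epsilon}{\epsilon}-\frac H2|\epsilon|^2\Big).
\end{equation}
Let $\pi_+$ be the projection onto the positive spectrum of $\DD_\partial$. Since $\ker\DD_\partial=0$ by \eqref{Bar}, the Atiyah--Patodi--Singer map $\epsilon\mapsto(\DD\epsilon,\pi_+\epsilon|_\partial)$ is Fredholm of index zero from $H^1$ to $L^2\times\pi_+H^{1/2}$; see \cite{BB}. This remains true if a zeroth order term is added to $\DD$.

\subsection{Energy conditions}
Fix a constant $c>0$.
\begin{df}
Given $(\Om,g,k,E)$ and a smooth function $\eta\geq0$, define for tangent vectors $v$ with $|v|\leq1$
\begin{align*}
\EE(v):={}&\mu-J(v)-(1-|v|^2)|E|^2-\ip{E}{v}^2-2\sqrt{1-|v|^2}\,|\dv E|\\
&-2\Big(\sqrt{|d\eta|^2-v(\eta)^2}-c\eta-\eta^2\Big).
\end{align*}
We call $(\Om,g,k,E,\eta)$ a \emph{strict data set} if $\EE>0$ on the closed unit ball bundle.
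\end{df}
\begin{lem}\label{energy}
Consider an EMKG data set. Let $c^2\geq4(\ef^2-\mf^2)$ and $\eta:=\frac c4|\phi|^2$.\footnote{The correction $\frac14|\phi|^2$ also occurs in the monotone quantity of \cite{Lee}.} Then $\EE\geq0$. Moreover, for every unit vector $\nu$,
\begin{equation}\label{nullenergy}
\mu+J(\nu)\geq E_\nu^2+\mf^2|\phi|^2+\mu'+J'(\nu)\geq E_\nu^2.
\end{equation}
\end{lem}
\begin{proof}
Let $\omega:=\sqrt{1-|v|^2}$. We split $\mu-J(v)$ into three parts. By \eqref{extra}, $\mu'-J'(v)\geq2\omega|\rho'|$. The Maxwell part is
\begin{equation*}
|E|^2+|B|^2+2\ip{B}{v\times E}\geq|E|^2-|v\times E|^2=\omega^2|E|^2+\ip{E}{v}^2.
\end{equation*}
The scalar part is
\begin{equation*}
I:=|\Pi|^2+|D\phi|^2-2\Re(\Pi^\dag D_v\phi)+\mf^2|\phi|^2\geq\mf^2|\phi|^2.
\end{equation*}
Taking $v=-\nu$ gives \eqref{nullenergy}. We also obtain $\EE\geq0$ at the zeros of $\phi$, where $d\eta=0$.

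Where $\phi\neq0$, write $\Pi=(p_1+ip_2)\phi/|\phi|$ and $D\phi=(\alpha_1+i\alpha_2)\phi/|\phi|$, so that $\alpha_1=d|\phi|$. Let $y^2:=|\alpha_1|^2-\alpha_1(v)^2$ with $y\geq0$. Minimizing over $p_1$ and $\alpha_2$, we find
\begin{align*}
I\geq y^2+\omega^2p_2^2+\mf^2|\phi|^2&\geq y^2-\frac{c^2}4|\phi|^2+2\omega|\ef||\phi||p_2|\\
&\geq c|\phi|y-\frac{c^2}2|\phi|^2+2\omega\big|\ef\,\Im(\phi^\dag\Pi)\big|.
\end{align*}
Since $c|\phi|y=2\sqrt{|d\eta|^2-v(\eta)^2}$ and $\frac{c^2}2|\phi|^2=2c\eta$, adding the three parts gives $\EE\geq0$.
\end{proof}
The Riemannian counterpart of a strict data set is the following.
\begin{df}\label{dfweighted}
For a metric $g$, a vector field $E$ and a smooth function $\eta\geq0$, let
\begin{equation*}
\VV[g,E,\eta]:=\tfrac12|E|^2+|\dv E|+2\big(|d\eta|-c\eta-\eta^2\big).
\end{equation*}
Given also a smooth function $u>0$, we call $(\Om,g,E,\eta,u)$ a \emph{weighted data set} if
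\begin{equation}\label{weighted}
\tfrac12R-\Delta\log u-\tfrac12|d\log u|^2>\VV[g,E,\eta].
\end{equation}
Its \emph{weighted mean curvature} is $\hf:=H+\nu(\log u)-2\eta$.
\end{df}

\section{Main theorem}\label{secmain}
\subsection{Statement of the main theorem}
\begin{thm}\label{main}
Consider an EMKG data set with $\partial\Om=S\sqcup T$, where $S$ is an untrapped sphere and $T$ is a possibly empty union of weakly trapped surfaces. Let $c>0$ satisfy $c^2\geq4(\ef^2-\mf^2)$, and let $\eta=\frac c4|\phi|^2$. Assume that
\begin{equation}\label{small}
\HH+E_\nu-2\eta>c\qquad\text{on }S.
\end{equation}
Then $\lambda_1(a^2\ga)\geq1$ for every smooth function $a$ on $S$ such that
\begin{equation*}
0<a\leq\tfrac12\HH+E_\nu-\eta.
\end{equation*}
\end{thm}
Condition \eqref{small} says that $S$ is small compared with the length $1/c$. Equality in the conclusion holds for round balls in Minkowski space.

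\subsection{Main intermediate results}
\begin{thm}\label{M1}
Under the assumptions of Theorem \ref{main}, for every $\ve>0$ there is a strict data set whose only boundary component is $S$, with the following properties. The sphere $S$ is untrapped, its metric is $\rho^2\ga$ with $|\rho-1|\leq\ve$, and $\HH,E_\nu,\eta$ differ on $S$ from their original values by at most $\ve$.
\end{thm}
Theorem \ref{M1} is proved in Section \ref{secstrict} by explicit modifications of $g$ and $k$.
\begin{thm}\label{M2}
Let $(\Om,g,k,E,\eta)$ be a strict data set with untrapped boundary $S$, and let $\ve>0$. Then there is a weighted data set $(\Om,\gb,\Eb,\bar\eta,u)$ such that, on $S$,
\begin{equation*}
\gb|_{TS}=\ga,\qquad\gb(\Eb,\nb)=E_\nu,\qquad\hf=\HH+E_\nu-2\eta-\ve,
\end{equation*}
where $\nb$ is the outward unit normal for $\gb$.
\end{thm}
Theorem \ref{M2} is proved in Section \ref{secreduction}, using the system solved in Section \ref{secsystem}.
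\begin{thm}\label{M3}
Let $(\Om,g,E,\eta,u)$ be a weighted data set whose boundary is a sphere $S$ with $\hf>c$. Then $\lambda_1(a^2\ga)>1$ for every smooth function $a$ with $0<a\leq\frac12(\hf+E_\nu)$.
\end{thm}
Theorem \ref{M3} is proved in Section \ref{secriem}.

\subsection{Proof of the main theorem}
Let $a$ be as in Theorem \ref{main} and fix $0<\vartheta<1$. Apply Theorem \ref{M1} and then Theorem \ref{M2}. If $\ve$ is small enough, the resulting weighted data set has boundary metric $\rho^2\ga$ and satisfies
\begin{equation*}
\hf>c,\qquad\vartheta a/\rho\leq\tfrac12\big(\hf+\gb(\Eb,\nb)\big).
\end{equation*}
Theorem \ref{M3} gives $\lambda_1(\vartheta^2a^2\ga)>1$, that is, $\lambda_1(a^2\ga)>\vartheta$. Letting $\vartheta\to1$ proves Theorem \ref{main}.

\section{Strict data and fill-ins}\label{secstrict}
We prove Theorem \ref{M1}. By Lemma \ref{energy}, we start with $\EE\geq0$.

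\subsection{The strict inequality}
Since $\Om$ is connected and has nonempty boundary, it carries a smooth function $y$ without critical points. Let $z:=-e^{\lambda y}$ and $g_s:=e^{2sz}g$, and keep $k,E,\eta$ fixed. The scalar curvature of $g_s$ is $e^{-2sz}(R-4s\Delta z-2s^2|dz|^2)$. All other terms of $\EE$ involve at most one derivative of the metric. Hence, for small $s>0$,
\begin{equation*}
\EE_{g_s}(e^{-sz}v)\geq\EE_g(v)-2s\Delta z-Cs\big(|z|+|dz|\big)-C_\lambda s^2,
\end{equation*}
where $C$ is independent of $\lambda$. We have $-\Delta z=(\lambda^2|dy|^2+\lambda\Delta y)e^{\lambda y}$. Taking $\lambda$ large and then $s$ small therefore gives $\EE>0$.

Strictness is an open condition. Add a small constant to $\eta$, so that $\eta>0$. Near each component of $T$, we also want $P<-|H|$ or $P>|H|$. The conformal change replaces $H$ by $e^{-sz}(H+2s\,\nu(z))$, so we must compensate for it. To do so, let $\ell$ be a smooth function which vanishes near $S$, and equals $-1$ near the components of $T$ with $P\leq-|H|$ and $+1$ near the others. Together with $g_s$, use
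\begin{equation*}
k_s:=k+sA\lambda e^{\lambda y}\ell\,g,
\end{equation*}
where $A$ is a constant. On $T$, the conformal change alters $H$ and $P$ by at most $Cs\lambda e^{\lambda y}+C_\lambda s^2$, for $\lambda\geq1$. If $A$ is large, independently of $\lambda$, the strict trapping inequalities thus hold for small $s$. The change of $k$ alters $\EE$ by at most $C_As\lambda e^{\lambda y}+4sA\lambda^2|dy|e^{\lambda y}+C_\lambda s^2$. The middle term has the same order in $\lambda$ as the gain $2s\lambda^2|dy|^2e^{\lambda y}$, so the two cannot be compared directly. We therefore choose the conformal factor differently when $T\neq\emptyset$, in such a way that $\nu(z)=0$ on $T$.

Fix $C$ as above and a constant $C_*>0$. There is a smooth function $z\leq0$ with
\begin{equation}\label{zchoice}
-\Delta z>C_*\big(|dz|+1\big)\quad\text{in }\Om,\qquad\nu(z)=0\quad\text{on }T.
\end{equation}
Indeed, solve $-\Delta z=C_*\big(\sqrt{1+|dz|^2}+1\big)$ with $z=0$ on $S$ and $\nu(z)=0$ on $T$, and subtract a constant. This problem is solvable by the Leray--Schauder theorem, applied with the right hand side multiplied by $t\in[0,1]$. If the solutions were unbounded in $C^1$, then after normalization the $W^{2,p}$ estimates would give a nonzero solution of $-\Delta z=tC_*|dz|$ with the same boundary conditions. The strong maximum principle and Hopf's lemma exclude this.

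To avoid error terms proportional to $|z|$, we now rescale all the fields. Adding a constant, arrange that $z\geq0$, and set
\begin{equation*}
g_s:=e^{2sz}g,\qquad k_s:=e^{sz}k,\qquad E_s:=e^{-2sz}E,\qquad\eta_s:=e^{-sz}\eta.
\end{equation*}
If $z$ were constant, each term of $\EE$ would be multiplied by $e^{-2sz}$, except for $2c\eta\geq0$, which would be multiplied by the larger factor $e^{-sz}$. Consequently,
\begin{equation*}
e^{2sz}\EE_s(e^{-sz}v)\geq\EE(v)-2s\Delta z-C''s|dz|-s^2|dz|^2,
\end{equation*}
where $C''$ depends only on the maxima of $|k|$, $|E|$ and $\eta$. With $C_*=C''+1$ in \eqref{zchoice}, we obtain $\EE_s>0$ for small $s$. On $T$, both $H$ and $P$ are multiplied by $e^{-sz}$, so $T$ is still weakly trapped. This second deformation is the one we use; it works equally well when $T=\emptyset$. Having fixed a small $s$, we add $s'\ell g_s$ to $k_s$ and $s'$ to $\eta_s$, with $0<s'\ll s$. The data remain strict, $\eta$ is positive, and each component of $T$ satisfies $P<-|H|$ or $P>|H|$. The data on $S$ change arbitrarily little, and the metric of $S$ changes conformally.

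\subsection{Filling in the trapped surfaces}
Consider a component of $T$ with $P<-|H|$; in the other case, reverse the sign of both modifications below. Attach a handlebody along it, and extend $g,k,E$ and $\eta>0$ smoothly. Let $x$ be the distance to $T$ in the handlebody. There is a collar $\{0\leq x\leq3x_0\}$ on which $\EE>0$ and the level sets of $x$ satisfy $P<-|H|$.

Choose $0\leq\chi_1\leq1$ vanishing for $x\leq x_0$ and equal to $1$ for $x\geq2x_0$. Replace $k$ by $k-\lambda\chi_1g$ in the handlebody. Where $x\geq2x_0$, this leaves $J$ unchanged and adds $3\lambda^2-2\lambda\tr k$ to $\mu$. For $\lambda$ large, we thus have $\EE>0$ outside $\{x_0\leq x\leq2x_0\}$. The level sets in the collar still satisfy $P<-|H|$.

Next choose $\chi_2(x)\geq0$ supported in $(0,3x_0)$ and equal to $1$ on $[x_0,2x_0]$. Replace $k$ by $k-\lambda'\chi_2\,dx^2$. This adds $-\lambda'\chi_2P$ to $\mu$, and it adds
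\begin{equation*}
\dv\big(\lambda'\chi_2(g-dx^2)\big)=-\lambda'\chi_2H\,dx
\end{equation*}
to $J$. Hence $\EE$ increases by at least $\lambda'\chi_2(-P-|H|)$, and it is positive everywhere once $\lambda'$ is large. Repeating this for each component of $T$ proves Theorem \ref{M1}.

\section{The coupled Jang system}\label{secsystem}
In this section, $S=\partial\Om$ is untrapped. No energy condition is used.

\subsection{Warped Jang graphs}
Given functions $f$ and $\psi$, we set
\begin{gather*}
\gb:=g+e^{2\psi}df^2,\qquad\Ga:=\sqrt{1+e^{2\psi}|df|^2},\qquad v:=\Ga^{-1}e^\psi\nabla f,\\
N:=e^\psi\Ga,\qquad\Eb:=\Ga^{-1}E,\qquad Z:=2\psi+\log\Ga.
\end{gather*}
Then $\gb^{-1}=g^{-1}-v\otimes v$, $1-|v|^2=\Ga^{-2}$ and $dV_\gb=\Ga\,dV_g$. We write $\bar\nabla$ for the gradient of $\gb$, and $X_\nb:=\gb(X,\nb)$. For vector fields $X$ and $1$--forms $\alpha$, we have
\begin{gather}
|X|_\gb\leq\Ga|X|,\qquad\Ga^{-1}|\alpha|\leq|\alpha|_\gb\leq|\alpha|,\qquad N^{-1}\dv(NX)=\dvb X+X(\psi),\label{basic1}\\
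N\bar\nabla f=v,\qquad v(f)=Ne^{-2\psi}-N^{-1}\geq0,\qquad|df|_\gb\leq e^{-\psi}.\label{basic2}
\end{gather}
Moreover, $|\Eb|_\gb^2=\Ga^{-2}|E|^2+\ip Ev^2\leq|E|^2$ and $\dvb\Eb=\Ga^{-1}\dv E$. Therefore
\begin{equation}\label{Ebar}
\EE(v)=\mu-J(v)-\tfrac12|\Eb|^2_\gb-|\dvb\Eb|-\VV[\gb,\Eb,\eta].
\end{equation}
We introduce the vector fields
\begin{gather*}
\kappa:=\gb^{-1}k(v,\cdot)-\ip{\Eb}{v}v,\qquad b:=2\Eb+\kappa,\\
q:=\bar\nabla\log\Ga-\kappa,\qquad Y:=\Eb-\bar\nabla\psi,\qquad W:=2Y-q=b-\bar\nabla Z.
\end{gather*}
By \eqref{basic1}, $|\kappa|_\gb\leq|k|+|E|$ and $|b|_\gb\leq|k|+3|E|$. For $0<\tau\leq1$, our Jang equation is
\begin{equation}\label{J}
\dv v=\tr k-k(v,v)-\ip{\Eb}{v}+\tau f\quad\text{in }\Om,\qquad f=0\quad\text{on }S.
\end{equation}
\begin{prop}\label{curv}
If \eqref{J} holds, then the scalar curvature $\bar R$ of $\gb$ satisfies
\begin{equation}\label{Rbar}
\tfrac12\bar R\geq\mu-J(v)+|q|_\gb^2-|q|_\gb|Y|_\gb-N^{-1}\dv(Nq)+\tau f\tr k.
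\end{equation}
On $S$, we have $\gb|_{TS}=\ga$ and $X_\nb=\Ga X_\nu$ for every vector $X$, and
\begin{equation}\label{bdry}
\Eb_\nb=E_\nu,\qquad q_\nb=\Ga v_\nu(P-v_\nu H),\qquad\bar H-q_\nb=\Ga(H-v_\nu P).
\end{equation}
\end{prop}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\subsection{The system and its parameters}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For constants $C_0,C_1\geq1$ and $L\geq C_1$, define
\begin{equation*}
\src(\psi):=C_0\chi(\psi)-\src_-(\psi),\qquad\src_-(\psi):=C_1\big(1-\chi(\psi-L)\big).
\end{equation*}
The second equation is
\begin{equation}\label{F}
\dv(NW)=N\src(\psi)\quad\text{in }\Om,\qquad W_\nb=-C_0\chi(\psi)\quad\text{on }S.
\end{equation}
\begin{prop}\label{existence}
There are constants $C_0,C_1,C$, depending only on $(\Om,g,k,E)$, with the following property. For all $0<\tau\leq1$ and $L\geq C_1$, the system \eqref{J}, \eqref{F} has a smooth solution $(f,\psi)$ such that
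\begin{equation}\label{bounds}
\tau|f|\leq\max|\tr k|,\qquad\psi\geq-C_0,\qquad\int_\Om\src_-(\psi)\leq C\tau^{-1}e^{-L}.
\end{equation}
\end{prop}
We prove this by a homotopy. For $t\in[0,1]$, let $(\mathrm{S}_t)$ be the system obtained from \eqref{J}, \eqref{F} by replacing $(k,E)$ with $(tk,tE)$, the boundary value $-C_0\chi$ with $-tC_0\chi$, and $\src$ with
\begin{equation*}
\src_t(\psi):=t\,\src(\psi)-2(1-t)\psi.
\end{equation*}
When discussing $(\mathrm{S}_t)$, we form $\Eb,\kappa,b,q,Y,W,\mu,J$ with $(tk,tE)$. Note that
\begin{equation}\label{srcprop}
\src_t\geq C_0\ \text{ if }\psi\leq-C_0,\qquad\src_t\leq2C_0\ \text{ if }\psi\geq-C_0,\qquad\src_t\leq-C_1\ \text{ if }\psi\geq L+1.
\end{equation}
Below, constants $C$ depend only on the data, while constants $C'$ may also depend on $\tau$ and $L$. Neither depends on $t$.

\subsection{Estimates for \texorpdfstring{$f$}{f} and \texorpdfstring{$\psi$}{psi}}
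\begin{lem}\label{floor}
If $C_0$ is large enough, depending only on the data, then every smooth solution of $(\mathrm{S}_t)$ with $0<t\leq1$ satisfies $\tau|f|\leq\max|\tr k|$, $|\dv v|\leq C$ and $\psi\geq-C_0$.
\end{lem}
\begin{proof}
At an interior extremum of $f$, the first equation reads $e^\psi\Delta f=t\tr k+\tau f$. This gives the bound for $f$, and hence the bound for $\dv v$. Suppose now that $\min\psi<-C_0$.

Assume first that the minimum is attained at an interior point, so that $d\psi=0$ and $\nabla^2\psi\geq0$ there. The metric $\gb$ is induced on the graph $z=f$ in the warped product $g+e^{2\psi}dz^2$. At this point, the graph has mean curvature $\pm\dv v$. The Gauss equation therefore gives
\begin{equation*}
\bar R\leq R-2\Ric(v,v)-2\big(|v|^2\Delta\psi-\nabla^2\psi(v,v)\big)+(\dv v)^2\leq C.
\end{equation*}
Since $|Y|_\gb\leq|E|$ at this point, \eqref{Rbar} yields $-N^{-1}\dv(Nq)\leq C$. We also have $\Delta_\gb\psi\geq0$. Hence
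\begin{equation*}
\src_t(\psi)=N^{-1}\dv(NW)=2\dvb\Eb-2\Delta_\gb\psi-N^{-1}\dv(Nq)\leq C,
\end{equation*}
with $C$ independent of $C_0$ and $C_1$. This contradicts \eqref{srcprop} if $C_0>C$.

Assume next that the minimum is attained on $S$, so that $\nb(\psi)\leq0$. By \eqref{bdry} and $H>|P|$,
\begin{equation*}
q_\nb=\Ga v_\nu(tP-v_\nu H)\leq t|P|\,\Ga|v|(1-|v|)\leq t|P|.
\end{equation*}
Thus $-tC_0=W_\nb=2tE_\nu-2\nb(\psi)-q_\nb\geq-t(2|E|+|P|)$, which is false for large $C_0$.
\end{proof}
We fix $C_0$ from now on. In particular, $N\geq e^{-C_0}$ and $Z\geq-2C_0$.

\subsection{Estimate for \texorpdfstring{$Z$}{Z}}
Fix a smooth vector field $\xi$ on $\Om$ with $\xi=\nu$ on $S$, and set
\begin{equation*}
C_b:=\max\big(|k|+3|E|+3C_0e^{C_0}|\xi|\big),\qquad C_1:=2C_b^2+1.
\end{equation*}
\begin{lem}\label{ceiling}
Every smooth solution of $(\mathrm{S}_t)$ with $0<t\leq1$ satisfies $|Z|+|\psi|+|df|\leq C'$.
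\end{lem}
\begin{proof}
Define
\begin{equation*}
\Lambda:=(C_1+2C_0)e^{2L+2},\qquad U:=Z+\tfrac12\Lambda f^2,\qquad b':=b+3C_0N^{-1}\xi.
\end{equation*}
Then $|U-Z|\leq C'$, and $|b'|_\gb\leq C_b$ by \eqref{basic1}. By \eqref{basic2},
\begin{equation*}
N(\bar\nabla U-b')=-NW+\Lambda fv-3C_0\xi.
\end{equation*}
On $S$, the $\nu$--component of this field is $tC_0e^\psi\chi(\psi)-3C_0\leq0$. In $\Om$, \eqref{basic2}, \eqref{srcprop} and Lemma \ref{floor} give
\begin{equation*}
\dv\big(N(\bar\nabla U-b')\big)\geq N\big(\Lambda e^{-2\psi}-\src_t(\psi)\big)-C'\geq C_1N-C'.
\end{equation*}
Multiply by $e^{jU}$ with $j\geq3$ and integrate by parts. Using $|b'(U)|\leq\frac12|dU|_\gb^2+\frac12C_b^2$, we obtain
\begin{equation}\label{cacc}
\frac j2\int_\Om Ne^{jU}|dU|^2_\gb+\Big(C_1-\frac j2C_b^2\Big)\int_\Om Ne^{jU}\leq C'\int_\Om e^{jU}.
\end{equation}
Let $I(m):=\int_\Om e^{mU}$. Since $N\geq e^{Z/2}$, the case $j=4$ gives $I(9/2)\leq C'I(4)$. By H\"older's inequality, $I(4)\leq C'$.

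Next, the lower bound for $\psi$ implies
\begin{equation*}
N=e^{Z-\psi}\leq C'e^U,\qquad N|dU|_\gb^2\geq e^{3\psi-Z}|dU|^2\geq\frac1{C'}e^{-U}|dU|^2.
\end{equation*}
As $U$ is bounded below, \eqref{cacc} gives $\int_\Om e^{(j-1)U}|dU|^2\leq C'I(j+1)$, with $C'$ independent of $j$. The Sobolev inequality for $e^{(j-1)U/2}$ then yields
\begin{equation*}
I(3j-3)^{1/3}\leq C'j^2I(j+1).
\end{equation*}
With $m_n:=3+3^n$ and $j=m_n-1$, this reads $I(m_{n+1})^{1/3}\leq C'm_n^2I(m_n)$. Since $m_0=4$ and $\sum3^{-n}\log(C'm_n^2)<\infty$, the numbers $I(m_n)^{3^{-n}}$ are bounded. Hence $U\leq C'$. The remaining bounds follow from $Z=2\psi+\log\Ga$, $\psi\geq-C_0$ and $\Ga\geq1$.
\end{proof}

\subsection{Proof of Proposition \ref{existence}}
We take $(f,Z)$ as the unknowns. The relation $Z=2\psi+\frac12\log(1+e^{2\psi}|df|^2)$ determines $\psi$ as a smooth function of $(Z,|df|^2)$. Thus $v=\mathsf{a}(Z,|df|^2)\nabla f$ for a smooth function $\mathsf{a}>0$. With $p:=e^\psi|df|$, we have
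\begin{equation*}
p^2\sqrt{1+p^2}=e^Z|df|^2,\qquad|v|=p/\sqrt{1+p^2}.
\end{equation*}
At fixed $Z$, the length $|v|$ therefore has positive derivative with respect to $|df|$. It follows that
\begin{equation*}
\dv v=A^{ij}(Z,df)\nabla_i\nabla_jf+\partial_Z\mathsf{a}\,\ip{dZ}{df}
\end{equation*}
with $A$ smooth and positive definite.

\paragraph{Higher order estimates.} By Lemma \ref{ceiling}, the second equation of $(\mathrm{S}_t)$ is a uniformly elliptic linear equation for $Z$ in divergence form, with bounded coefficients, bounded right hand side and bounded conormal data. The De Giorgi--Nash estimate up to the boundary \cite{Nittka} bounds $Z$ in $C^\alpha(\Om)$ for some $\alpha>0$. The first equation is then a quasilinear divergence equation for $f$, with H\"older dependence on the point and bounded right hand side. Since $|df|\leq C'$, we may alter its flux for large gradients to make it uniformly elliptic. By \cite[Theorem 1]{Lieberman}, $f$ is bounded in $C^{1,\alpha}(\Om)$, after decreasing $\alpha$. Linear Schauder theory now bounds, in turn, $Z$ in $C^{1,\alpha}$, $f$ in $C^{2,\alpha}$, and $Z$ in $C^{2,\alpha}$, uniformly in $t$.

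\paragraph{The fixed point.} Let $(\tilde f,\tilde Z)\in\mathcal{X}:=C^{1,1/2}(\Om)^2$ and $t\in[0,1]$. A tilde marks a quantity computed from $(\tilde f,\tilde Z)$. First solve the linear problem
\begin{equation*}
\tilde A^{ij}\nabla_i\nabla_jf+\widetilde{\partial_Z\mathsf{a}}\,\ip{d\tilde Z}{df}-\tau f=t\big(\tr k-k(\tilde v,\tilde v)-\tilde\Ga^{-1}\ip{E}{\tilde v}\big),\qquad f|_S=0.
\end{equation*}
It has a unique solution $f\in C^{2,1/2}$. Compute $\psi,N,\gb,b\in C^{1,1/2}$ from $(f,\tilde Z)$ and $(tk,tE)$. Then solve the coercive linear problem
\begin{equation*}
\dv\big(N(b-\bar\nabla Z)\big)+N(Z-\tilde Z)=N\src_t(\psi),\qquad(b-\bar\nabla Z)_\nb=-tC_0\chi(\psi).
\end{equation*}
It has a unique solution $Z\in C^{2,1/2}$. The map $(\tilde f,\tilde Z,t)\mapsto(f,Z)$ from $\mathcal{X}\times[0,1]$ to $\mathcal{X}$ is continuous and compact. For $t=0$, we get $f=0$ and $\src_0(\psi)=-\tilde Z$, and hence $Z=0$. Fixed points are smooth by bootstrapping and solve $(\mathrm{S}_t)$, so they form a bounded subset of $\mathcal{X}$. The Leray--Schauder theorem \cite[Theorem 11.6]{GT} provides a solution for $t=1$.

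\paragraph{The integral bound.} Integrating \eqref{F} over $\Om$ gives
\begin{equation*}
\int_\Om N\src_-(\psi)=C_0\int_\Om N\chi(\psi)+C_0\int_Se^\psi\chi(\psi).
\end{equation*}
On $\{\psi\leq1\}$, we have $N\leq9\,v(f)+9e^{C_0}$ by \eqref{basic2}. Also $\int_\Om v(f)=-\int_\Om f\dv v\leq C\tau^{-1}$. The right hand side above is therefore at most $C\tau^{-1}$. Since $N\geq e^L$ wherever $\src_-(\psi)\neq0$, the last bound in \eqref{bounds} follows. Proposition \ref{existence} is proved.

\section{Reduction to weighted data}\label{secreduction}
We prove Theorem \ref{M2}. Let $\sigma:=\min\EE>0$, and let $(f,\psi)$ be given by Proposition \ref{existence}. We will choose parameters $\delta,\varrho_*,\tau,L$ in this order. In this section, the norms and inner products of $q,Y,\Eb$ and of the field $G$ below are taken with $\gb$.

\subsection{Estimate for the scalar curvature}
Define
\begin{equation*}
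G:=\bar\nabla\psi-\tfrac12q=\Eb-q-\tfrac12W.
\end{equation*}
Then $q=(\Eb-G)-\frac12W$ and $\Eb-G=Y+\frac12q$. By \eqref{F} and \eqref{basic1},
\begin{align*}
-N^{-1}\dv(Nq)&=\tfrac12\src+\dvb(G-\Eb)-\big(Y+\tfrac12q\big)(\psi)\\
&=\tfrac12\src+\dvb(G-\Eb)+\tfrac12|G|^2-\tfrac12|\Eb|^2+\tfrac12|Y|^2-\tfrac18|q|^2.
\end{align*}
We insert this in \eqref{Rbar}, and use \eqref{Ebar} together with
\begin{equation*}
\tfrac78|q|^2-|q||Y|+\tfrac12|Y|^2\geq\tfrac18\big(|q|^2+|Y|^2\big).
\end{equation*}
The result is
\begin{equation}\label{pre}
\tfrac12\bar R-\dvb G-\tfrac12|G|^2-\VV[\gb,\Eb,\eta]\geq\sigma+\tfrac18\big(|q|^2+|Y|^2\big)-\src_--|\tau f\tr k|.
\end{equation}

\subsection{The shield}
Set
\begin{equation*}
\varrho:=\log\Ga+\tfrac12\log(1+f^2)\geq0,\qquad\bar\eta:=\eta+\delta\varrho.
\end{equation*}
By \eqref{basic2}, \eqref{bounds} and the definition of $q$, we have $|d\varrho|_\gb\leq|q|+C_2$, where $C_2:=\max(|k|+|E|)+e^{C_0}$. Since $c>0$ and $\eta\geq0$,
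\begin{equation}\label{shield}
\VV[\gb,\Eb,\bar\eta]\leq\VV[\gb,\Eb,\eta]+\tfrac1{16}|q|^2+16\delta^2+2C_2\delta-2\delta^2\varrho^2.
\end{equation}
Let $\theta_0:=\min_S(H-|P|)>0$. We choose $\delta>0$, then $\varrho_*>0$, and then $\tau$, so that
\begin{gather*}
16\delta^2+2C_2\delta\leq\tfrac14\sigma,\qquad2\delta\leq\theta_0,\qquad2\delta\max_S\HH\leq\ve\theta_0,\\
2\delta^2\varrho_*^2=C_1+\max|\tr k|^2,\qquad\tau e^{\varrho_*}\max|\tr k|\leq\tfrac14\sigma.
\end{gather*}
None of these choices involves $L$.

Where $\varrho\geq\varrho_*$, the term $2\delta^2\varrho^2$ dominates $\src_-+|\tau f\tr k|$, by \eqref{bounds}. Where $\varrho\leq\varrho_*$, both $\Ga$ and $|f|$ are at most $e^{\varrho_*}$, so that $|\tau f\tr k|\leq\frac14\sigma$. Thus \eqref{pre} and \eqref{shield} give
\begin{equation}\label{post}
\tfrac12\bar R-\dvb G-\tfrac12|G|^2-\VV[\gb,\Eb,\bar\eta]\geq\tfrac12\sigma+\tfrac1{16}\big(|q|^2+|Y|^2\big)-\src_-\mathbf{1}_{\{\Ga\leq e^{\varrho_*}\}}.
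\end{equation}
On $S$, the function $H':=\Ga(H-v_\nu P)$ satisfies $H'\geq\HH$ and $H'\geq\theta_0\Ga\geq\theta_0\varrho$. Since $W_\nb\leq0$, we deduce from \eqref{bdry} that
\begin{equation}\label{postbdry}
\bar H+G_\nb-2\bar\eta\geq\Big(1-\frac{2\delta}{\theta_0}\Big)H'+E_\nu-2\eta\geq\HH+E_\nu-2\eta-\ve=:\hf_0.
\end{equation}

\subsection{Construction of the weight}
Consider the quadratic form
\begin{equation*}
\mathcal{Q}(w):=\int_\Om\Big(2|dw|_\gb^2+\big(\tfrac12\bar R-\VV[\gb,\Eb,\bar\eta]\big)w^2\Big)dV_\gb+\int_S(\bar H-2\bar\eta-\hf_0)w^2.
\end{equation*}
\begin{lem}
If $L$ is large enough, then $\mathcal{Q}(w)\geq\frac\sigma4\int_\Om w^2dV_\gb$ for all $w\in H^1(\Om)$.
\end{lem}
\begin{proof}
By \eqref{post}, \eqref{postbdry} and an integration by parts,
\begin{equation*}
\mathcal{Q}(w)\geq\mathcal{Q}_+(w)-\int_{\{\Ga\leq e^{\varrho_*}\}}\src_-w^2\,dV_\gb,
\end{equation*}
where
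\begin{equation*}
\mathcal{Q}_+(w):=\int_\Om\Big(\tfrac12|2\bar\nabla w-wG|_\gb^2+\big(\tfrac12\sigma+\tfrac1{16}|q|^2+\tfrac1{16}|Y|^2\big)w^2\Big)dV_\gb.
\end{equation*}
Let $\hat w:=\Ga^{-1/2}w$. By \eqref{basic1},
\begin{equation*}
|d\hat w|^2+\hat w^2\leq\Ga\Big(\big|dw-\tfrac12w\,d\log\Ga\big|_\gb^2+w^2\Big).
\end{equation*}
We have $|G|\leq|E|+|Y|+|q|$ and $|d\log\Ga|_\gb\leq|q|+C_2$. The Sobolev inequality of the fixed metric $g$ therefore gives
\begin{equation*}
\|\hat w\|_{L^6(g)}^2\leq C_\sigma\mathcal{Q}_+(w),
\end{equation*}
where $C_\sigma$ depends only on the data and on $\sigma$. Consequently,
\begin{equation*}
\int_{\{\Ga\leq e^{\varrho_*}\}}\src_-w^2\,dV_\gb\leq e^{2\varrho_*}\int_\Om\src_-\hat w^2\,dV_g\leq C_\sigma e^{2\varrho_*}\|\src_-\|_{L^{3/2}(g)}\mathcal{Q}_+(w).
\end{equation*}
By \eqref{bounds} and $0\leq\src_-\leq C_1$, the norm $\|\src_-\|_{L^{3/2}(g)}$ tends to $0$ as $L\to\infty$ with $\tau$ fixed. Hence $\mathcal{Q}\geq\frac12\mathcal{Q}_+$ for large $L$.
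\end{proof}
Fix such an $L$. Replace $\VV[\gb,\Eb,\bar\eta]$ in $\mathcal{Q}$ by a smooth function $\VV'$ which exceeds it by an amount between $0$ and $\sigma/8$. The new form has a first eigenvalue $\lambda>0$ and a smooth eigenfunction $w$, positive up to the boundary:
\begin{equation*}
-2\Delta_\gb w+\big(\tfrac12\bar R-\VV'\big)w=\lambda w,\qquad2\nb(w)+(\bar H-2\bar\eta-\hf_0)w=0.
\end{equation*}
Set $u:=w^2$. Since $\Delta_\gb\log u+\frac12|d\log u|_\gb^2=2w^{-1}\Delta_\gb w$, the first equation gives \eqref{weighted}. The second says that $\hf=\hf_0$. Together with Proposition \ref{curv}, this proves Theorem \ref{M2}.

\section{Estimates for weighted data}\label{secriem}
We prove Theorem \ref{M3}. In this section, $G:=\nabla\log u$.

\subsection{The bubble}
Regard $\Om$ as a domain in a slightly larger manifold. Among sets $O\subset\Om$ of finite perimeter, minimize
\begin{equation*}
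\mathcal{A}(O):=\int_{\partial^*O}u-\int_Ou\,(c+2\eta),
\end{equation*}
where the part of the reduced boundary lying on $S$ is counted. A minimizer $O_0$, possibly empty, exists by compactness and lower semicontinuity.

Extend $\nu$ as the unit normal of the surfaces parallel to $S$. Since $\hf>c$, we have $\dv(u\nu)>u(c+2\eta)$ on a collar $\mathcal{C}$ bounded by one of them. The divergence theorem gives
\begin{equation*}
\mathcal{A}(O)-\mathcal{A}(O\setminus\mathcal{C})\geq\int_{O\cap\mathcal{C}}\big(\dv(u\nu)-u(c+2\eta)\big).
\end{equation*}
Thus $O_0$ avoids $\mathcal{C}$. By the regularity theory for almost minimizers of perimeter \cite{Maggi}, its boundary is a smooth closed embedded surface.

Let $\Om'$ be the closure of the component of $\Om\setminus\overline{O_0}$ containing $S$, and write $\partial\Om'=S\sqcup\Sigma$. On $\Sigma$, which may be empty, let $\nu$ point out of $O_0$. The first variation of $\mathcal{A}$ gives
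\begin{equation}\label{EL}
H+G_\nu=c+2\eta\qquad\text{on }\Sigma.
\end{equation}
\begin{lem}\label{stab}
Let $a_\Sigma:=\sqrt{(c^2+E_\nu^2)/2}$ on $\Sigma$. Each component $\Sigma_i$ of $\Sigma$ is a sphere, and $\int_{\Sigma_i}a_\Sigma^2<4\pi$.
\end{lem}
\begin{proof}
Let $\mathrm{II}$ be the second fundamental form of $\Sigma_i$. The second variation of $\mathcal{A}$, with normal speed $u^{-1/2}$ on $\Sigma_i$, gives
\begin{equation*}
0\leq\int_{\Sigma_i}\Big(\tfrac14|G^\top|^2-|\mathrm{II}|^2-\Ric(\nu,\nu)+\ip{\nabla_\nu G}{\nu}-2\nu(\eta)\Big).
\end{equation*}
We have
\begin{equation*}
|\mathrm{II}|^2+\Ric(\nu,\nu)\geq\tfrac12R-K+\tfrac12H^2,\qquad\ip{\nabla_\nu G}{\nu}=\dv G-\dv_\Sigma G^\top-HG_\nu.
\end{equation*}
Using \eqref{weighted} and then \eqref{EL}, we infer
\begin{equation*}
\int_{\Sigma_i}K>\int_{\Sigma_i}\Big(\tfrac12(H+G_\nu)^2+\tfrac12|E|^2-2c\eta-2\eta^2\Big)=\frac12\int_{\Sigma_i}\big(c^2+|E|^2\big).
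\end{equation*}
As $\Sigma_i$ is orientable, the Gauss--Bonnet theorem gives both claims.
\end{proof}

\subsection{The Hardy inequality}
\begin{lem}\label{hardy}
For every smooth function $\vp$ on $\Om'$,
\begin{equation*}
\int_{\Om'}\Big(\tfrac14|2\nabla\vp-\vp G|^2+\big(|d\eta|-c\eta-\eta^2\big)\vp^2\Big)\geq\int_\Sigma\eta\vp^2-\int_S\eta\vp^2.
\end{equation*}
\end{lem}
\begin{proof}
Let $y:=\eta\vp^2/u\geq0$ on $\Om'$. For almost every $s>0$, the inequality $\mathcal{A}(O_0\cup\{y>s\})\geq\mathcal{A}(O_0)$ reads
\begin{equation*}
\int_{\{y=s\}}u+\int_{S\cap\{y>s\}}u-\int_{\Sigma\cap\{y>s\}}u\geq\int_{\{y>s\}}u\,(c+2\eta).
\end{equation*}
Integrating in $s$ and using the coarea formula, we obtain
\begin{equation*}
\int_{\Om'}u|dy|\geq\int_{\Om'}(c\eta+2\eta^2)\vp^2+\int_\Sigma\eta\vp^2-\int_S\eta\vp^2.
\end{equation*}
On the other hand, $u\nabla y=\vp^2\nabla\eta+\eta\vp(2\nabla\vp-\vp G)$, and so
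\begin{equation*}
u|dy|\leq\big(|d\eta|+\eta^2\big)\vp^2+\tfrac14|2\nabla\vp-\vp G|^2.
\end{equation*}
The lemma follows from these two inequalities.
\end{proof}
Let $n$ be the outward normal of $\Om'$, so that $n=\nu$ on $S$ and $n=-\nu$ on $\Sigma$. Let $H_n$ be the corresponding mean curvature.
\begin{prop}\label{escobar}
Let $a$ be as in Theorem \ref{M3}. For every smooth $\vp\not\equiv0$ on $\Om'$,
\begin{equation}\label{esc}
\int_{\Om'}\Big(4|d\vp|^2+\tfrac12R\vp^2\Big)+\int_{\partial\Om'}H_n\vp^2>2\int_Sa\vp^2-2\int_\Sigma a_\Sigma\vp^2.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{weighted},
\begin{equation*}
\tfrac12R>\dv(G+E)+\tfrac12|G|^2+\tfrac12|E|^2+2\big(|d\eta|-c\eta-\eta^2\big).
\end{equation*}
After an integration by parts, the left hand side of \eqref{esc} is therefore strictly greater than
\begin{align*}
&\int_{\Om'}\Big(\tfrac12|2\nabla\vp-\vp E|^2+\tfrac12|2\nabla\vp-\vp G|^2+2\big(|d\eta|-c\eta-\eta^2\big)\vp^2\Big)\\
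&\qquad+\int_{\partial\Om'}\big(H_n+\ip{G+E}{n}\big)\vp^2.
\end{align*}
By Lemma \ref{hardy} and \eqref{EL}, this is at least
\begin{equation*}
\int_S(\hf+E_\nu)\vp^2-\int_\Sigma(c+E_\nu)\vp^2.
\end{equation*}
It remains to note that $\hf+E_\nu\geq2a$ and $c+E_\nu\leq2a_\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{M3}}
Choose a smooth function $\rho>0$ on $\Om'$, equal to $a$ on $S$ and to $a_\Sigma$ on $\Sigma$. The left hand side of \eqref{esc} is invariant under $(g,\vp)\mapsto(\rho^2g,\rho^{-1/2}\vp)$. For the rest of the proof we work with the metric $\rho^2g$, for which \eqref{esc} becomes
\begin{equation*}
\int_{\Om'}\Big(4|d\vp|^2+\tfrac12R\vp^2\Big)+\int_{\partial\Om'}(H_n-2\varsigma)\vp^2>0,\qquad\varsigma:=\begin{cases}1&\text{on }S,\\-1&\text{on }\Sigma.\end{cases}
\end{equation*}
The metric of $S$ is now $a^2\ga$. By Lemma \ref{stab}, each $\Sigma_i$ has area less than $4\pi$, so $\lambda_1(\Sigma_i)>1$ by \eqref{Bar}. Let $\vp>0$ be the first eigenfunction of this form, and let $V:=2\nabla\log\vp$. Then
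\begin{equation*}
\Theta:=\tfrac14R-\dv V-\tfrac12|V|^2>0\quad\text{in }\Om',\qquad\tfrac12H_n+\ip Vn=\varsigma\quad\text{on }\partial\Om'.
\end{equation*}
We use the connection of Gibbons--Hull \cite{GH}, with $V$ in the role of the electric field:
\begin{equation*}
\hat\nabla_i\epsilon:=\nabla_i\epsilon+\tfrac12V\cdot e_i\cdot\epsilon,\qquad\hat\DD\epsilon:=\sum_ie_i\cdot\hat\nabla_i\epsilon=\DD\epsilon+\tfrac12V\cdot\epsilon.
\end{equation*}
The Clifford relation $V\cdot e_i=-e_i\cdot V-2V_i$ gives
\begin{equation*}
|\hat\nabla\epsilon|^2-|\hat\DD\epsilon|^2=|\nabla\epsilon|^2-|\DD\epsilon|^2-V(|\epsilon|^2)+\tfrac12|V|^2|\epsilon|^2.
\end{equation*}
Hence \eqref{Reilly} becomes
\begin{equation}\label{witten}
\int_{\Om'}\Big(|\hat\nabla\epsilon|^2-|\hat\DD\epsilon|^2+\Theta|\epsilon|^2\Big)=\int_{\partial\Om'}\Big(\Re\ip{\DD_\partial\epsilon}{\epsilon}-\varsigma|\epsilon|^2\Big).
\end{equation}
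Suppose that $\hat\DD\epsilon=0$ and $\pi_+\epsilon=0$ on $\Sigma$. The contribution of $\Sigma_i$ to the right hand side is at most $(1-\lambda_1(\Sigma_i))\int_{\Sigma_i}|\epsilon|^2\leq0$. If also $\pi_+\epsilon=0$ on $S$, then the contribution of $S$ is nonpositive as well, and so $\epsilon=0$. The Atiyah--Patodi--Singer map of $\hat\DD$ is thus injective. As its index is zero, it is surjective.

We may therefore solve $\hat\DD\epsilon=0$ with $\pi_+\epsilon=0$ on $\Sigma$, and with $\pi_+\epsilon$ equal on $S$ to a nonzero eigenspinor of eigenvalue $\lambda_1(a^2\ga)$. For this spinor, \eqref{witten} gives
\begin{equation*}
0<\int_{\Om'}\Theta|\epsilon|^2\leq\big(\lambda_1(a^2\ga)-1\big)\int_S|\epsilon|^2.
\end{equation*}
This proves Theorem \ref{M3}, and with it Theorem \ref{main}.

\section{Conclusion}\label{secconclusion}
Stable surfaces with $\theta_+=0$ obey the area--charge inequality $|S|\geq4\pi Q(S)^2$; see \cite{DJR}. We use the case of equality to define extremality without reference to the exterior.
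\begin{df}
A boundary component $S$ of an EMKG data set is an \emph{extremal section of mass $M$} if $\theta_+=0$ and $\theta_-<0$ on $S$, $S$ is stable, $\phi=0$ on $S$, and
\begin{equation*}
|Q(S)|=M,\qquad|S|=4\pi M^2.
\end{equation*}
\end{df}
\begin{thm}[Third law]\label{thirdlaw}
Consider an EMKG data set with $\partial\Om=S\sqcup T$, where $S$ is an extremal section of mass $M$ and $T$ is a possibly empty union of weakly trapped surfaces. Then
\begin{equation*}
(\ef^2-\mf^2)M^2\geq\frac14.
\end{equation*}
If $E$ is normal to $S$ along $S$, then the inequality is strict.
\end{thm}
The replacement $(E,B,\ef)\mapsto(-E,-B,-\ef)$ preserves Definition \ref{dfdata}, so we may assume that $Q(S)=M$. We will apply Theorem \ref{main} to a sphere slightly inside $S$.

\subsection{Untrapped spheres inside the horizon}
The next lemma combines the infinitesimal rigidity of the area--charge inequality, for which see \cite{GM,Mendes}, with Galloway's foliation by surfaces of constant expansion \cite{Galloway}.
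\begin{lem}\label{inside}
The surface $S$ is a round sphere of radius $M$, on which $E_\nu=1/M$ and $\dv E=0$. A neighborhood of $S$ in $\Om$ is smoothly foliated by spheres $S_t$, $-t_0<t\leq0$, with $S_0=S$, such that $S_t$ is untrapped for $t<0$ and
\begin{equation}\label{excess}
\int_{S_t}E_\nu^2\geq4\pi(1+\alpha|t|)+O(t^2)
\end{equation}
for some constant $\alpha>0$.
\end{lem}
\begin{proof}
Let $\vp>0$ satisfy $\delta_\vp\theta_+\geq0$. Integrating \eqref{variation}, and using \eqref{nullenergy} and the Cauchy--Schwarz inequality, we find
\begin{equation*}
0\leq\int_S\vp^{-1}\delta_\vp\theta_+\leq\int_SK-\int_SE_\nu^2\leq4\pi-\frac{(4\pi M)^2}{|S|}=0.
\end{equation*}
All of these inequalities are thus equalities. Hence $S$ is a sphere, and on $S$
\begin{equation*}
\delta_\vp\theta_+=0,\qquad\zeta=d\log\vp,\qquad\chi_+=0,\qquad E_\nu=\frac1M,\qquad\mu+J(\nu)=\frac1{M^2}.
\end{equation*}
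Then \eqref{variation} gives $K=M^{-2}$. By \eqref{nullenergy}, $\mu'+J'(\nu)=0$, which forces $\rho'=0$ by \eqref{extra}. Since $\phi=0$, we get $\dv E=0$ on $S$.

Formula \eqref{variation} now reduces to $\delta_w\theta_+=-\vp\Delta_S(w/\vp)$. Extend the data smoothly beyond $S$. We look for a normal graph of height $t\vp+w$ over $S$, with $\int_Sw/\vp=0$, on which $\theta_+$ equals a constant $\theta$. The linearized map
\begin{equation*}
(w,\theta)\mapsto-\vp\Delta_S(w/\vp)-\theta
\end{equation*}
is an isomorphism between the corresponding H\"older spaces. The implicit function theorem yields a smooth family $S_t$ with constant expansion $\theta(t)$, $\theta(0)=0$, and normal speed $\vp_t>0$, $\vp_0=\vp$. For $t\leq0$, these spheres lie in $\Om$.

On $S$, we have $H=-\frac12\theta_->0$. Set $\alpha:=|S|^{-1}\int_S\vp H>0$. For $t\leq0$,
\begin{equation*}
|S_t|=4\pi M^2(1-\alpha|t|)+O(t^2),\qquad Q(S_t)=M+O(t^2),
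\end{equation*}
where the second expansion uses $\dv E=0$ on $S$. The Cauchy--Schwarz inequality gives \eqref{excess}.

Finally, integrating \eqref{variation} over $S_t$, we obtain for small $t<0$
\begin{equation*}
\theta'(t)\int_{S_t}\vp_t^{-1}-\theta(t)\int_{S_t}\big(\tr k-\tfrac12\theta(t)\big)\leq4\pi-\int_{S_t}E_\nu^2<0.
\end{equation*}
After multiplication by a positive integrating factor, $\theta$ is therefore strictly decreasing. As $\theta(0)=0$, we have $\theta(t)>0$ for $t<0$. By continuity $\theta_-<0$ on $S_t$, so $S_t$ is untrapped.
\end{proof}

\subsection{Proof of Theorem \ref{thirdlaw}}
Suppose that the conclusion fails. We first choose $c$ so that \eqref{small} holds on $S_t$ for small $t<0$. Since $\phi=0$ on $S$, we have $\eta=O(t^2)$ on $S_t$ for any choice of $c$.

If $(\ef^2-\mf^2)M^2<\frac14$, choose $0<c<1/M$ with $c^2\geq4(\ef^2-\mf^2)$. Then \eqref{small} holds because $E_\nu=1/M+O(t)$.

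Otherwise, $(\ef^2-\mf^2)M^2=\frac14$ and $E^\top=0$ on $S$. Take $c=1/M$. Along the normal flow, at $t=0$,
\begin{equation*}
\partial_tE_\nu=\vp\dv E-\dv_S(\vp E^\top)-\vp HE_\nu=-\frac{\vp H}M<0.
\end{equation*}
Hence $E_\nu-2\eta>1/M$ on $S_t$ for small $t<0$, and \eqref{small} holds again.

In both cases, apply Theorem \ref{main} to the part of $\Om$ bounded by $S_t$ and $T$, with $a_t:=E_\nu-\eta>0$. If $\ga_t$ is the metric of $S_t$, we obtain $\lambda_1(a_t^2\ga_t)\geq1$. However, $a_t^2\ga_t$ is a smooth family of metrics which is round of radius $1$ at $t=0$. By \eqref{excess}, its area is at least $4\pi(1+\alpha|t|)+O(t^2)$. Lemma \ref{BG} gives
\begin{equation*}
\lambda_1(a_t^2\ga_t)^2\leq1-\alpha|t|+o(t)<1
\end{equation*}
for small $t<0$. This contradiction proves Theorem \ref{thirdlaw}.

\begin{rk}
Smoothness is assumed for convenience. Sections \ref{secstrict} and \ref{secconclusion} differentiate the data a fixed finite number of times, and a strict data set stays strict under mollification. Theorem \ref{thirdlaw} therefore also holds for $C^n$ data with $n$ large, which is the setting of Theorem \ref{Leethm}.
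\end{rk}

\subsection{Proofs of Theorems \ref{thirdintro} and \ref{sizeintro}}
Suppose that a hypersurface $\Om$ as in Theorem \ref{thirdintro} exists. It carries an EMKG data set. On the symmetry sphere $S$, we have $\phi=0$, $\chi_+=0$, $\theta_-<0$, $|Q(S)|=M$, $|S|=4\pi M^2$ and $K=\mu+J(\nu)=M^{-2}$, and $E$ is normal to $S$. The normal bundle of $S$ in the spacetime has a parallel frame, so its connection form $\zeta$ is exact. Writing $\zeta=d\log\vp$, we get $\delta_\vp\theta_+=0$ from \eqref{variation}. Thus $S$ is an extremal section, and Theorem \ref{thirdlaw} contradicts \eqref{BF}. This proves Theorem \ref{thirdintro}.

For Theorem \ref{sizeintro}, we may assume that $Q=|Q|>M$. Suppose that $(\ef^2-\mf^2)r^2\leq\frac14$, and take $c=1/r$. The sphere $S$ is untrapped, $\eta=0$ on $S$, and the constant
\begin{equation*}
a:=\tfrac12\HH+E_\nu=\frac1r\sqrt{1-\frac{2M}r+\frac{Q^2}{r^2}}+\frac Q{r^2}
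\end{equation*}
satisfies $a>r^{-1}|1-Q/r|+Q/r^2\geq1/r$. Hence \eqref{small} holds, while $\lambda_1(a^2\ga)=1/(ar)<1$. This contradicts Theorem \ref{main}.

\appendix
\section{Proof of Proposition \ref{curv}}\label{app}
\subsection{The curvature identity}
We first derive the generalized Schoen--Yau identity of \cite{BK} in the form we need. Consider the static spacetime $-e^{2\psi}dt^2+\gb$. The graph $t=f$ has induced metric $g$. If $n$ is its future unit normal, then $\partial_t=N(n-v)$ along the graph. Since $\partial_t$ is Killing, the second fundamental form of the graph is
\begin{equation*}
h=\frac1{2N}\mathcal{L}_{Nv}g=\frac{e^\psi}\Ga\big(\nabla^2f+d\psi\otimes df+df\otimes d\psi\big).
\end{equation*}
The Einstein tensor $\mathbf{G}$ of a static metric satisfies $\mathbf{G}(\partial_t,\cdot)=-\frac12\bar R\,\partial_t^\flat$. Evaluating on $n$ and using the Gauss--Codazzi equations, we get
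\begin{equation*}
\tfrac12\bar R=\mu_h-J_h(v),
\end{equation*}
where $\mu_h,J_h$ are formed with $(g,h)$. Set
\begin{equation*}
\Xi:=h-k,\qquad\varpi:=\Xi-(\tr\Xi)g.
\end{equation*}
Then
\begin{align*}
\mu_h-\mu&=-\ip{\varpi}{h}+\tfrac12\big(|\Xi|^2-(\tr\Xi)^2\big),\\
J_h(v)-J(v)&=N^{-1}\dv(N\varpi v)-\ip{\varpi}{h}.
\end{align*}
Therefore
\begin{equation}\label{SY}
\tfrac12\bar R=\mu-J(v)+\tfrac12\big(|\Xi|^2-(\tr\Xi)^2\big)-N^{-1}\dv(N\varpi v).
\end{equation}

\subsection{The interior inequality}
The two formulas for $h$ give
\begin{equation*}
h(v,\cdot)=d\log\Ga+v(\psi)v^\flat,\qquad\tr h=N^{-1}\dv(Nv)=\dv v+v(\psi)+v(\log\Ga).
\end{equation*}
We also have $\ip Yv=\ip{\Eb}v-\Ga^{-2}v(\psi)$. Combining these with \eqref{J}, we find
\begin{equation}\label{twoid}
\varpi v=q-\tau fv,\qquad\tr\Xi-\Xi(v,v)=\tau f-\ip Yv.
\end{equation}
Since $v(f)\geq0$, \eqref{SY} yields
\begin{equation*}
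\tfrac12\bar R\geq\mu-J(v)+\mathcal{I}-N^{-1}\dv(Nq)+\tau f\tr k,
\end{equation*}
where $\mathcal{I}:=\frac12\big(|\Xi|^2-(\tr\Xi)^2\big)+\tau f\tr\Xi$. It remains to bound $\mathcal{I}$ from below.

At a given point, write $v=|v|e$ with $|e|=1$. Let $\beta:=\Xi(e,e)$, let $m$ be the component of $\Xi e$ orthogonal to $e$, and let $\omega$ be the trace of $\Xi$ on $e^\perp$. Set $x:=\omega-\tau f$. Since $|\Xi|^2\geq\beta^2+2|m|^2+\frac12\omega^2$,
\begin{equation*}
\mathcal{I}\geq|m|^2-\beta x-\tfrac14\omega^2+\tau f\omega.
\end{equation*}
The identities \eqref{twoid} read
\begin{equation*}
q=|v|(m-xe),\qquad\beta=-\Ga^2\big(x+\ip Yv\big).
\end{equation*}
The vector $e$ has $\gb$--length $\Ga$ and is $\gb$--orthogonal to $e^\perp$, on which $\gb=g$. Hence
\begin{equation*}
|q|_\gb^2=|v|^2|m|^2+(\Ga^2-1)x^2,\qquad\Ga^2|x\ip Yv|\leq|q|_\gb|Y|_\gb.
\end{equation*}
We conclude that
\begin{equation*}
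\mathcal{I}\geq|q|_\gb^2-|q|_\gb|Y|_\gb+x^2-\tfrac14\omega^2+\tau f\omega.
\end{equation*}
The last three terms add up to $\frac12\omega^2+(\tau f-\frac12\omega)^2\geq0$. This proves \eqref{Rbar}.

\subsection{The boundary identities}
On $S$, we have $f=0$. Thus $\gb|_{TS}=\ga$, $v=v_\nu\nu$, $\nb=\Ga^{-1}\nu$ and $X_\nb=\Ga X_\nu$. In particular, $\Eb_\nb=E_\nu$. Every Lie derivative of $e^{2\psi}df^2$ vanishes on $TS\times TS$, so $\bar H=\Ga^{-1}H$. Next, $\tr_Sh=v_\nu H$, and \eqref{twoid} gives
\begin{equation*}
q_\nu=-v_\nu\tr_S\Xi=v_\nu(P-v_\nu H).
\end{equation*}
Since $\Ga^{-2}+v_\nu^2=1$, the identities \eqref{bdry} follow.

\paragraph{Note on Section 4.1.} The first two paragraphs of Section 4.1 describe a trial deformation, with $z=-e^{\lambda y}$, which does not suffice when $T$ is only weakly trapped. The proof takes from them only the conformal formula for the scalar curvature and the definition of $\ell$. It consists of the deformation beginning at \eqref{zchoice}, applied to the original data. Conditions \eqref{zchoice} are unchanged when a constant is added to $z$, and the normalization used is $z\geq0$.
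\end{document}
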